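# Null controllability for parabolic equations with log-Lipschitz coefficients and the optimal modulus of continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which moduli of continuity of the diffusion matrix guarantee null controllability of the heat equation by a localized internal control. In dimension $n\ge3$, every uniformly elliptic symmetric matrix with modulus $\sigma$ gives a null controllable equation if and only if
$$\sigma(r)=o\big(r\log(1/r)\big)\qquad(r\downarrow0).$$
Sufficiency holds in every dimension and every positive time. It extends to time-dependent matrices, to globally Lipschitz nonlinearities involving the gradient, and to the modulus $r\log(1/r)$ with a small leading coefficient. For a large leading coefficient, we construct a time-independent log-Lipschitz matrix for which null controllability fails in every time. We also prove upper and lower bounds of the same form for the cost of fast controls.

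## 1 Introduction

The aim of this paper is to find the weakest continuity assumption on a diffusion matrix under which the associated heat equation can be driven to rest. Throughout, $\Omega\subset\mathbb R^n$ is a bounded connected open set with $C^\infty$ boundary, and $\omega\subset\Omega$ is nonempty and open. Given $T>0$, write $Q=(0,T)\times\Omega$ and $Q_\omega=(0,T)\times\omega$. The control system is
$$
\begin{cases}
\partial_ty-\operatorname{div}(A(t,x)\nabla y)=f(t,x,y,\nabla y)+\mathbf 1_\omega h&\text{in }Q,\\
y=0&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y_0&\text{in }\Omega,
\end{cases}\tag{1.1}
$$
with real-valued state $y$ and control $h$.

Null controllability is classical when $A$ is Lipschitz. The case of rough coefficients is raised as an open problem in Zuazua's survey [24]. Some continuity is necessary, since there are Hölder continuous counterexamples [7, 23]. This leaves two questions.

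**(a)** Does null controllability hold for general matrices with a modulus of continuity weaker than Lipschitz?

**(b)** What is the exact threshold, and is it the same as the threshold for unique continuation?

The obstacle in (a) is that the Carleman weight must be convexified at a rate proportional to $\|\nabla A\|_\infty$. Smoothing $A$ leaves an error of second order, which cannot be absorbed by the usual weights that blow up in time. The obstacle in (b) is that the known counterexamples violate unique continuation. They say nothing about classes in which that property holds.

We answer (a) in Theorem 1.4, and we answer (b) for $n\ge3$ in Theorem 1.6 and Corollary 1.7. The two thresholds turn out to be different. The positive result adapts the weighted contraction and truncation method that Zhang and Li [22] developed for semilinear Schrödinger equations. Here the truncated object is the principal part of the operator.

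### 1.1 Comparison with existing works

Null controllability from arbitrary open sets goes back to Lebeau and Robbiano [15] and to Fursikov and Imanuvilov [8]. Imanuvilov and Yamamoto [10] treated Lipschitz principal coefficients and sources of negative order. Burq and Moyano [2] allowed measurable control sets for Lipschitz coefficients, and Le Balc'h and Thabouti [14] recently allowed unbounded potentials. Jumps across regular interfaces were handled in [5, 16]. In one dimension, Alessandrini and Escauriaza [1] covered bounded measurable time-independent coefficients. Theorem 1.4 goes below Lipschitz regularity in every dimension, with no structural assumption on the matrix or its singular set.

On the negative side, Pliś [20] and Miller [19] disproved unique continuation for Hölder coefficients. Mandache [18] did so for every modulus with $\int_0^1dr/\sigma(r)<\infty$. Filonov [7] constructed a compactly supported eigenfunction, and Q. S. Zhang [23] recorded that this rules out null controllability. In the opposite direction, Tarama [21] proved uniqueness in the Cauchy problem for certain non-Lipschitz elliptic operators. Jeznach [11] proved strong unique continuation in divergence form for a class of Osgood moduli that contains $r\log(1/r)$. Our counterexample lies inside this class.

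Several ingredients of the proof have earlier sources. Smoothing coefficients at a frequency-dependent scale goes back to [4]. It has recently been combined with Carleman estimates for scalar Hölder coefficients in [17, 25]. The exponent $1/3$ in time appears in the unique continuation theorem of Koch and Tataru [12]. The weighted contraction in [22] builds on [9], and iteration on shrinking time intervals originates in [15].

The counterexample passes a solution from one Fourier mode to the next, as in [7, 13, 18–20]. It then uses quasimodes to obstruct control, as was done for waves in [3, 6]. Its new feature is a coupling that leaves a whole line of Fourier modes undisturbed. This allows infinitely many constructions to occupy the same region.

### 1.2 Main results

We impose the following conditions on $A$ and $f$.

**Assumption 1.1.** The matrix $A$ is real and symmetric on $\overline Q$, with $\Lambda^{-1}I\le A\le\Lambda I$ for some $\Lambda\ge1$. There are $\beta\in(1/3,1]$ and $D_0,D_1\ge0$ such that
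$$|A(t,x)-A(t',x')|\le D_0\big(|t-t'|^\beta+|x-x'|\big)+D_1|x-x'|\log_+\frac1{|x-x'|}.$$

**Assumption 1.2.** The function $f$ is measurable, $f(\cdot,\cdot,0,0)\in L^2(Q)$, and
$$|f(t,x,z,p)-f(t,x,z',p')|\le L_f\big(|z-z'|+|p-p'|\big).$$

For an interval $I$, let $\mathcal W(I)=L^2(I;H^1_0(\Omega))\cap H^1(I;H^{-1}(\Omega))$, which embeds in $C(\overline I;L^2(\Omega))$. For $y_0\in L^2(\Omega)$ and $h\in L^2(Q_\omega)$, the standard energy method gives a unique solution $y\in\mathcal W(0,T)$ of (1.1). Norms without a subscript are $L^2$ norms.

**Definition 1.3.** Let $f=0$. System (1.1) is *null controllable in time $T$* if each $y_0\in L^2(\Omega)$ admits a control $h\in L^2(Q_\omega)$ with $y(T)=0$. The *cost* is
$$\mathcal C(T)=\sup_{\|y_0\|=1}\inf\{\|h\|:y(T)=0\}.$$
By the closed graph theorem, null controllability is equivalent to $\mathcal C(T)<\infty$.

Our first result gives exact control to trajectories.

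**Theorem 1.4.** *Let $n\ge1$. There is $c_*>0$, depending only on $\Omega,\omega,\Lambda$, with the following property. Suppose that Assumptions 1.1 and 1.2 hold and that*
$$c_*D_1<\delta<\tfrac14\min\{1,\,3\beta-1\}.\tag{1.2}$$
*Let $T>0$, let $y_0\in L^2(\Omega)$, and let $\bar y$ be any solution of the uncontrolled equation. Then there is a control for which $y(T)=\bar y(T)$ and*
$$\|h\|_{L^2(Q_\omega)}\le C\exp\Big(CT^{-\frac{1+\delta}{1-\delta}}\Big)\|y_0-\bar y(0)\|.\tag{1.3}$$
*The constant $C$ depends only on $\Omega,\omega,\Lambda,\beta,D_0,D_1,L_f,\delta$. The sizes of $D_0$ and $L_f$ are unrestricted.*

A *modulus* is a continuous, nondecreasing, concave function $\sigma:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. For a time-independent matrix, $A\in C^\sigma$ means that $|A(x)-A(x')|\le C\sigma(|x-x'|)$ for some $C$.

**Example 1.5.** Suppose that $\sigma(r)=o(r\log(1/r))$. A uniformly elliptic symmetric $A\in C^\sigma$ then satisfies Assumption 1.1 with $\beta=1$, any $D_1>0$, and a suitable $D_0$. Theorem 1.4 gives $\mathcal C(T)\le C_\varepsilon\exp(C_\varepsilon T^{-1-\varepsilon})$ for every $\varepsilon>0$. This covers the moduli $r\log^p(1/r)$ with $0<p<1$, and $r\log(1/r)/\log\log(1/r)$.

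The second result shows that the restriction on $D_1$ and the loss in (1.3) are both necessary.

**Theorem 1.6.** *Let $n\ge3$ and $\Omega\setminus\overline\omega\neq\varnothing$. There are $\Lambda$ and $C^*$, depending only on $\Omega$ and $\omega$, with the following property. Let $0<\gamma\le2$, and let $\sigma$ be a modulus with*
$$\limsup_{r\downarrow0}\frac{\sigma(r)}{r\log(1/r)}>0.\tag{1.4}$$
*Then there is a time-independent $A\in C^\sigma$, satisfying Assumption 1.1 with $D_1=C^*\gamma$, such that the following holds for $f=0$.*

*(i) If $\gamma>1$, system (1.1) is not null controllable in any time $T>0$.*

*(ii) If $\gamma<1$, there are $c>0$ and a sequence $T_\nu\to0$ such that*
$$\mathcal C(T_\nu)\ge\exp\Big(c\,T_\nu^{-\frac{1+\gamma}{1-\gamma}}\Big).$$

Combining Example 1.5 with part (i) gives the classification.

**Corollary 1.7.** *Let $n\ge3$, $\Omega\setminus\overline\omega\ne\varnothing$, $T>0$ and $f=0$, and let $\sigma$ be a modulus. System (1.1) is null controllable in time $T$ for every uniformly elliptic symmetric $A\in C^\sigma$ if and only if $\sigma(r)=o(r\log(1/r))$.*

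**Remark 1.8.** (1) The systems in Theorem 1.6 are approximately controllable in every time. Indeed, by [11, Theorem 1.1], a solution of a symmetric uniformly elliptic equation $\operatorname{div}(\mathsf A\nabla U)=0$ with log-Lipschitz $\mathsf A$ on a connected domain is zero if it vanishes on an open subset. Apply this in dimension $n+1$ to $U=e^{\sqrt\mu z}\phi(x)$, where $\phi$ is an eigenfunction with eigenvalue $\mu$. It follows that no eigenfunction vanishes on $\omega$, which is the usual criterion for approximate controllability.

(2) We do not identify the critical value of $D_1$. We make no optimality claim for $n\le2$ or for the exponent $\beta$.

### 1.3 Main idea of the proof

The argument has three steps.

*1. Truncation at the Carleman scale.* Mollifying $A$ at the spatial scale $1/\kappa$ gives a matrix $a$ with Lipschitz constant of order $D_1\log\kappa$. Convexification costs the exponential of this constant. That is only a power $\kappa^\delta$, and $\delta$ is small when $D_1$ is small.

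*2. Contraction from the parameter gain.* The Carleman estimate gains $\kappa^{-3/2}$. A resolvent at the Carleman frequency, which replaces the Bessel regularizer of [22], extends the resulting control operator to $H^{-1}$ sources. Its norm into $H^1$ is about $\kappa^{1/2+2\delta}$. The error $A-a$ is small enough to compensate for this factor, so one contraction absorbs both the rough part of $A$ and the nonlinearity. This reduces the state exponentially in time $\kappa^{\delta-1}$. Repeating with increasing $\kappa$ brings it to zero.

*3. Superposition of localized eigenfunctions.* A perturbation of size $\alpha\approx\gamma\ell\log(1/\ell)$ on a slab of width $\ell$ multiplies the decay rate of an eigenfunction by $1+\alpha$. After about $1/\ell$ slabs, the rate has gained a power of $1/\ell$. For $\gamma>1$ it exceeds the eigenvalue. We carry this out for a sequence of scales $\ell$ within a single matrix.

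### 1.4 Organization of the paper

Section 2 contains the truncation and the Carleman estimate. Theorem 1.4 is proved in Section 3 and Theorem 1.6 in Section 4. Appendix A supplies the coordinates that place the counterexample inside $\Omega$.

## 2 Parameter-dependent Carleman estimates

In Sections 2 and 3, "large $\kappa$" means $\kappa\ge\kappa_0$, where $\kappa_0$ depends only on the quantities listed after (1.3).

### 2.1 Truncation and weights

**Lemma 2.1.** *For large $\kappa$, there is a symmetric $a\in C^\infty(\mathbb R\times\overline\Omega)$ with $\Lambda^{-1}I\le a\le\Lambda I$ and*
$$|\nabla a|\le C_n(D_0+D_1\log\kappa),\qquad|\partial_ta|\le\kappa,\qquad\|A-a\|_{L^\infty(Q)}\le C\big(\kappa^{-1}\log\kappa+\kappa^{-3\beta/2}\big).\tag{2.1}$$

*Proof.* Extend $A$ constantly in time outside $[0,T]$. Extend it to a neighborhood of $\overline\Omega$ by composing with the nearest-point projection onto $\overline\Omega$. If $x\in\overline\Omega$ and $|x-x'|\le1/\kappa$, the projection of $x'$ is within $2/\kappa$ of $x$. Hence
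$$|A(t,x)-A(t,x')|\le2\kappa^{-1}(D_0+D_1\log\kappa).$$
Let $a$ be the convolution of $A$ with a nonnegative product mollifier of width $\kappa^{-1}$ in space and $\kappa^{-3/2}$ in time. This preserves symmetry and ellipticity and gives the third bound. Derivatives of a mollifier have mean zero. This gives the first bound, and also $|\partial_ta|\le CD_0\kappa^{3(1-\beta)/2}$. The last exponent is less than one because $\beta>1/3$. ∎

Fix a nonempty open set $\omega_0\Subset\omega$. By the construction in [8, Lemma 1.1], there is $\psi\in C^\infty(\overline\Omega)$ with
$$0<\psi\le1\ \text{ in }\Omega,\qquad\psi=0\ \text{ on }\partial\Omega,\qquad\nabla\psi\ne0\ \text{ on }\overline\Omega\setminus\omega_0.$$
For fixed $\delta\in(0,1/4)$, all other parameters are determined by $\kappa$:
$$\lambda=\delta\log\kappa,\qquad K=\kappa e^\lambda=\kappa^{1+\delta},\qquad m=\lambda K,\qquad\tau=\kappa^{\delta-1}.$$
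We work on an arbitrary subinterval of $(0,T)$ of length $\tau$, translated to $I=(0,\tau)$. Unmarked integrals are over $I\times\Omega$.

Fix a smooth $b:[0,1]\to[0,8]$ with $b=0$ on $[2/5,3/5]$ and $b=8$ outside $(1/5,4/5)$. Define
$$\varphi(t,x)=\kappa e^{\lambda\psi(x)}-Kb(t/\tau),\qquad\rho(x)=\kappa\lambda e^{\lambda\psi(x)}.$$
Then
$$\nabla\varphi=\rho\nabla\psi,\quad\nabla\rho=\lambda\rho\nabla\psi,\quad\kappa\lambda\le\rho\le m,\quad|\varphi_t|\le C\kappa^2,\quad|\varphi_{tt}|\le C\kappa^3.\tag{2.2}$$
The weight also satisfies
$$\varphi\le K,\qquad\varphi\ge0\ \text{ for }t\in[\tfrac{2\tau}5,\tfrac{3\tau}5],\qquad\varphi\le-7K\ \text{ for }t\notin(\tfrac\tau5,\tfrac{4\tau}5).\tag{2.3}$$
The conjugated operator and its formal adjoint are
$$\mathcal P=e^{-\varphi}\big(\partial_t-\operatorname{div}(a\nabla\,\cdot\,)\big)e^{\varphi},\qquad\mathcal P^*=e^{\varphi}\big(-\partial_t-\operatorname{div}(a\nabla\,\cdot\,)\big)e^{-\varphi}.$$

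### 2.2 The estimate for the truncated operator

Let $\mathcal D$ be the space of smooth functions on $\overline I\times\overline\Omega$ that vanish on $I\times\partial\Omega$ and near $t=0,\tau$. The computation below is that of [8]. What matters here is that $\lambda$ only needs to be linear in $\|\nabla a\|_\infty$.

**Proposition 2.2.** *There are $c_*,C>0$, depending only on $\Omega,\omega,\Lambda$, such that for $\delta>c_*D_1$ and large $\kappa$,*
$$\int\rho^3w^2\le C\Big(\|\mathcal P^*w\|^2+\int_{I\times\omega}\rho^3w^2\Big)\qquad(w\in\mathcal D).\tag{2.4}$$

*Proof.* Constants in this proof depend only on $\Omega,\omega,\Lambda$. Set $L=1+\|\nabla a\|_\infty$, and assume for now that $L\le\lambda\le\kappa$. Then $\lambda^2\le\rho$ and $\lambda\kappa^2\le\rho^2$. Put
$$q=a\nabla\psi\cdot\nabla\psi,\qquad Y=\rho\,a\nabla\psi,\qquad V=\rho^2q-\varphi_t,\qquad E=\rho|\nabla w|^2+\rho^3w^2.$$
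Since $\varphi_t$ does not depend on $x$, (2.1) and (2.2) give
$$
\begin{gathered}
\partial_iY=\lambda(\partial_i\psi)Y+O(L\rho),\qquad\operatorname{div}Y=\lambda\rho q+O(L\rho),\\
\operatorname{div}(VY)=3\lambda\rho^3q^2+O(L\rho^3),\qquad|V|\le C\rho^2,\qquad|V_t|\le C\rho^3.
\end{gathered}\tag{2.5}
$$
We have $-\mathcal P^*w=S_1w+S_2w+(2\lambda\rho q-\operatorname{div}Y)w$, where
$$S_1w=\operatorname{div}(a\nabla w)+Vw,\qquad S_2w=w_t-2Y\cdot\nabla w-2\lambda\rho qw.$$
The square of $2\lambda\rho q-\operatorname{div}Y$ is at most $C\lambda^2\rho^2\le C\rho^3$. Therefore
$$(S_1w,S_2w)\le\|\mathcal P^*w\|^2+C\int E.\tag{2.6}$$

We compute the left side by parts. The time derivative contributes
$$(S_1w,w_t)=\frac12\int\big(a_t\nabla w\cdot\nabla w-V_tw^2\big)\ge-C\int E.$$
With $\mathbf n$ the outer normal, the transport term is
$$
\begin{aligned}
(S_1w,-2Y\cdot\nabla w)={}&\int\Big[2\sum_i(a\nabla w)_i\,\partial_iY\cdot\nabla w-(\operatorname{div}Y)\,a\nabla w\cdot\nabla w-\big((Y\cdot\nabla)a\big)\nabla w\cdot\nabla w\Big]\\
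&+\int\operatorname{div}(VY)w^2-\int_{I\times\partial\Omega}(Y\cdot\mathbf n)(a\mathbf n\cdot\mathbf n)|\partial_{\mathbf n}w|^2.
\end{aligned}
$$
On $\partial\Omega$ we have $\nabla\psi=-|\nabla\psi|\mathbf n$, so $Y\cdot\mathbf n\le0$. The leading part of the first summand is $2\lambda\rho(a\nabla\psi\cdot\nabla w)^2\ge0$. Thus (2.5) gives
$$(S_1w,-2Y\cdot\nabla w)\ge\lambda\int\big(-\rho q\,a\nabla w\cdot\nabla w+3\rho^3q^2w^2\big)-CL\int E.$$
The last contribution is
$$(S_1w,-2\lambda\rho qw)=2\lambda\int\big(\rho q\,a\nabla w\cdot\nabla w-\rho^3q^2w^2\big)+2\lambda\int\big(w\,a\nabla w\cdot\nabla(\rho q)+\rho q\varphi_tw^2\big).$$
Its second term is $O(\int E)$, because $\lambda|\nabla(\rho q)|\le C\rho^2$ and $\lambda\rho|\varphi_t|\le C\rho^3$.

Adding the three contributions and using (2.6), we find
$$\lambda\int\big(\rho q\,a\nabla w\cdot\nabla w+\rho^3q^2w^2\big)\le\|\mathcal P^*w\|^2+CL\int E.$$
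The function $q$ is nonnegative, and it is bounded below outside $\omega_0$. Hence there is $C_0\ge1$ such that $\lambda\ge C_0L$ implies
$$\int E\le C\|\mathcal P^*w\|^2+2\int_{I\times\omega_0}E.$$

To remove the local gradient, take $\zeta\in C_c^\infty(\omega;[0,1])$ equal to one on $\omega_0$, and pair $\mathcal P^*w$ with $\zeta^2\rho w$. The time derivative drops out, and we obtain
$$\int\zeta^2\rho|\nabla w|^2\le C\int_{I\times\omega}\big(\rho|w||\mathcal P^*w|+\zeta\rho^2|w||\nabla w|+\rho^3w^2\big).$$
Young's inequality now yields (2.4).

Finally, set $c_*=C_0C_n$. If $\delta>c_*D_1$, then (2.1) shows that $C_0L\le\lambda\le\kappa$ for large $\kappa$, as required. ∎

## 3 Log-Lipschitz null controllability

Throughout this section, (1.2) holds.

### 3.1 Weighted linear control

Equip $\mathcal V=L^2(I;H_0^1(\Omega))$ with the norm
$$\|v\|_{\mathcal V}^2=\|\nabla v\|^2+m^2\|v\|^2,$$
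and give $\mathcal V'$ the dual norm. In particular, $\|F\|_{\mathcal V'}\le m^{-1}\|F\|$ for $F\in L^2$. Fix $\chi\in C_c^\infty(I;[0,1])$ with $\chi=1$ on $[\tau/5,4\tau/5]$ and $|\chi'|\le C/\tau\le C\kappa$.

**Proposition 3.1.** *For large $\kappa$, there is a linear map $F\mapsto(v_F,k_F,g_F)$ from $\mathcal V'$ to $\mathcal W(I)\times L^2(I\times\omega)\times L^2(I\times\Omega)$ such that*
$$\mathcal Pv_F=\chi F+\mathbf 1_\omega k_F+\chi'g_F,\qquad v_F(0)=v_F(\tau)=0,\tag{3.1}$$
$$\|v_F\|_{\mathcal V}\le Cm^2\kappa^{-3/2}\|F\|_{\mathcal V'},\qquad\|k_F\|+\|g_F\|\le Cm^3\|F\|_{\mathcal V'}.\tag{3.2}$$

*Proof. Step 1. Regularization of the source.* For $v\in\mathcal W(I)$ with $v(0)=0$, the symmetry of $a$ gives
$$\langle\mathcal Pv,v\rangle=\tfrac12\|v(\tau)\|^2+\int\big(a\nabla v\cdot\nabla v-Vv^2\big).$$
By (2.5), $|V|\le C_1m^2$. With $M=(C_1+1)m^2$, it follows that
$$\|v\|_{\mathcal V}\le\Lambda\|(\mathcal P+M)v\|_{\mathcal V'}.\tag{3.3}$$
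Let $z\in\mathcal W(I)$ solve $(\mathcal P+M)z=F$ with $z(0)=0$, and put $F_0=Mz$. Then
$$\mathcal Pz=F-F_0,\qquad\|z\|_{\mathcal V}\le\Lambda\|F\|_{\mathcal V'},\qquad\|F_0\|\le Cm\|F\|_{\mathcal V'}.$$

*Step 2. Duality.* Consider the subspace of $L^2(I\times\Omega)\times L^2(I\times\omega)$ formed by the pairs $(\mathcal P^*w,\rho^{3/2}w|_{I\times\omega})$ with $w\in\mathcal D$. By (2.4), the functional sending this pair to $\int F_0w$ is well defined, with norm at most $C\kappa^{-3/2}\|F_0\|$. Its Riesz representative $(u,k_0)$ in the closure of the subspace depends linearly on $F_0$. It satisfies
$$\int u\,\mathcal P^*w+\int_{I\times\omega}\rho^{3/2}k_0w=\int F_0w\quad(w\in\mathcal D),\qquad\|u\|+\|k_0\|\le C\kappa^{-3/2}\|F_0\|.\tag{3.4}$$

*Step 3. Regularity.* Set $k_F=-\chi\rho^{3/2}k_0$ and $F_1=\chi F_0+\mathbf 1_\omega k_F+\chi'u$. Testing (3.4) with $\chi w$ gives
$$\int\chi u\,\mathcal P^*w=\int F_1w$$
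for every smooth $w$ that vanishes on $I\times\partial\Omega$.

Let $\tilde u\in\mathcal W(I)$ solve $\mathcal P\tilde u=F_1$ with $\tilde u(0)=0$. For $\phi\in C_c^\infty(I\times\Omega)$, the Dirichlet solution of $\mathcal P^*w=\phi$, $w(\tau)=0$, is smooth up to the boundary, because the coefficients and the domain are smooth. Hence $\int\chi u\,\phi=\int F_1w=\int\tilde u\,\phi$. This shows that $\chi u=\tilde u\in\mathcal W(I)$. By (3.3), (3.4) and $m\ge\kappa$,
$$\|\chi u\|_{\mathcal V}\le\Lambda m^{-1}\|F_1+M\chi u\|\le Cm\kappa^{-3/2}\|F_0\|\le Cm^2\kappa^{-3/2}\|F\|_{\mathcal V'}.$$
The choices $g_F=z+u$ and $v_F=\chi g_F$ now satisfy (3.1) and (3.2). ∎

### 3.2 Control on a short interval

The difference $y-\bar y$ solves (1.1) with the nonlinearity $f(t,x,\bar y+z,\nabla\bar y+p)-f(t,x,\bar y,\nabla\bar y)$, which has the same Lipschitz constant. We may therefore assume that $\bar y=0$ and $f(t,x,0,0)=0$. Write
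$$f[y]=f(t,x,y,\nabla y),\qquad\mathcal M(y)=\partial_ty-\operatorname{div}(A\nabla y)-f[y].$$
Since $\tau\le1$, the energy identity and Gronwall's inequality give, for $y,\tilde y\in\mathcal W(I)$,
$$\|y-\tilde y\|_{C(\overline I;L^2)}+\|y-\tilde y\|_{L^2(I;H^1)}\le C\Big(\|y(0)-\tilde y(0)\|+\|\mathcal M(y)-\mathcal M(\tilde y)\|_{L^2(I;H^{-1})}\Big).\tag{3.5}$$

**Lemma 3.2.** *For large $\kappa$ and every $y_0\in L^2(\Omega)$, there is $h\in L^2(I\times\omega)$ such that the solution of $\mathcal M(y)=\mathbf 1_\omega h$, $y(0)=y_0$, satisfies*
$$\|h\|\le e^{2K}\|y_0\|,\qquad\|y(\tau)\|\le e^{-6K}\|y_0\|.$$

*Proof.* Let $y^0$ be the uncontrolled solution with initial state $y_0$. Choose a smooth $\eta:\overline I\to[0,1]$ with $\eta=1$ for $t\le2\tau/5$, $\eta=0$ for $t\ge3\tau/5$, and $|\eta'|\le C\kappa$. Put $r=\eta y^0$. The residual
$$R=-\mathcal M(r)=f[\eta y^0]-\eta f[y^0]-\eta'y^0$$
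is supported in $2\tau/5\le t\le3\tau/5$, where $\varphi\ge0$. By (3.5), $\|R\|\le C\kappa\|y_0\|$. Hence $\|e^{-\varphi}R\|_{\mathcal V'}\le C\|y_0\|$.

Define $\mathcal N:\mathcal V'\to\mathcal V'$ by
$$\mathcal N(F)=e^{-\varphi}\Big(R+\operatorname{div}\big((A-a)\nabla(e^\varphi v_F)\big)+f[r+e^\varphi v_F]-f[r]\Big).$$
By (2.2), $|\nabla(e^{\pm\varphi}v)|\le Ce^{\pm\varphi}(|\nabla v|+m|v|)$. Pairing with a test function in $\mathcal V$ and using (3.2), we get
$$\|\mathcal N(F)-\mathcal N(\tilde F)\|_{\mathcal V'}\le C\Big(\|A-a\|_\infty+\frac{L_f}m\Big)m^2\kappa^{-3/2}\,\|F-\tilde F\|_{\mathcal V'}.$$
Here $m^2\kappa^{-3/2}=\lambda^2\kappa^{1/2+2\delta}$, and (1.2) gives $\frac12+2\delta<\min\{1,\frac{3\beta}2\}$. By (2.1), the Lipschitz constant of $\mathcal N$ tends to zero as $\kappa\to\infty$. For large $\kappa$, there is therefore a fixed point $F$, with
$$\|F\|_{\mathcal V'}\le2\|\mathcal N(0)\|_{\mathcal V'}\le C\|y_0\|.$$

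Set $\tilde y=r+e^\varphi v_F$ and $h=e^\varphi k_F$. Then $\tilde y(0)=y_0$ and $\tilde y(\tau)=0$. By (3.1),
$$\mathcal M(\tilde y)=e^\varphi\big(\mathcal Pv_F-\mathcal N(F)\big)=\mathbf 1_\omega h+e^\varphi\big((\chi-1)F+\chi'g_F\big).$$
The last term vanishes for $t\in(\tau/5,4\tau/5)$. By (2.3) and (3.2), its norm in $L^2(I;H^{-1})$ is at most $Cm^4e^{-7K}\|y_0\|$. Comparing $\tilde y$ with the true solution through (3.5), we obtain
$$\|y(\tau)\|\le Cm^4e^{-7K}\|y_0\|,\qquad\|h\|\le Cm^3e^K\|y_0\|.$$
Since $Cm^4\le e^K$ for large $\kappa$, the lemma follows. ∎

### 3.3 The cascade and its cost

*Proof of Theorem 1.4.* Let $\kappa_0$ be the threshold in Lemma 3.2, and set
$$K_0=\max\Big\{\kappa_0^{1+\delta},\,(3/T)^{\frac{1+\delta}{1-\delta}}\Big\},\qquad K_j=2^jK_0,\qquad\tau_j=K_j^{-\frac{1-\delta}{1+\delta}}.$$
Because $\frac{1-\delta}{1+\delta}>\frac35$, we have $t_\infty:=\sum_j\tau_j\le3\tau_0\le T$.

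Let $t_0=0$ and $t_{j+1}=t_j+\tau_j$. Apply Lemma 3.2 successively on $(t_j,t_{j+1})$ with $K=K_j$. This gives controls $h_j$ with $\|y(t_{j+1})\|\le e^{-6K_j}\|y(t_j)\|$. Consequently,
$$\|h_0\|\le e^{2K_0}\|y_0\|,\qquad\|h_j\|\le e^{2K_j-6K_{j-1}}\|y_0\|=e^{-K_j}\|y_0\|\quad(j\ge1).$$
Concatenate these controls and extend by zero after $t_\infty$. The result belongs to $L^2(Q_\omega)$ and satisfies (1.3).

By uniqueness, the corresponding solution on $[0,T]$ coincides with the pieces constructed above. It is continuous in $L^2$, so $y(t_\infty)=0$. It then remains zero up to time $T$. ∎

## 4 Optimality of the modulus

The notation of this section is independent of Sections 2 and 3. We first work on $\mathbb R\times\mathbb T^2$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with coordinates $(s,X)$. For a real symmetric $2\times2$ matrix $G(s,X)$, let
$$\mathcal L_G=\partial_s^2+\operatorname{div}_X(G\nabla_X\,\cdot\,).$$
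Solutions may be complex valued. Matrix norms are operator norms.

### 4.1 Layers and the coupling of two modes

Fix a smooth even function $g:\mathbb R\to[1,2]$ with $g=1$ on $[-\frac12,\frac12]$ and $g=2$ outside $(-1,1)$.

**Definition 4.1.** A matrix $G=G_0(s)+B(s,X)$, with both terms smooth, symmetric and even in $s$, is *admissible* if the following conditions hold.

(i) $G_0-gI$ is supported in $\{2<|s|<3\}$, $\ \sup|G_0-gI|<1/10$, and $\sup|B|<1/10$.

(ii) For $s\ge0$, $B$ vanishes unless $s$ belongs to one of finitely many disjoint closed intervals $E\subset(2,3)$. These intervals, called *layers*, have total length less than $1/4$.

(iii) Each layer $E$ has a vector $\zeta_E\in\mathbb Z^2\setminus\{0\}$ such that, on $E$, the matrix $B$ depends only on $(s,\zeta_E\cdot X)$ and satisfies $B\zeta_E\cdot\zeta_E=0$.

Condition (iii) means that certain modes cross a layer undisturbed:
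$$\operatorname{div}_X\big(B\nabla_Xe^{i\xi\cdot X}\big)=0\qquad\text{for }s\in E,\ \xi\in\mathbb Z\zeta_E.\tag{4.1}$$
A matrix of this restricted form can still create or remove a small mode.

**Lemma 4.2.** *Let $\xi,\xi'\in\mathbb Z^2$ be linearly independent, with lengths at most $k$, and put $\zeta=\xi'-\xi$. Let $\epsilon(s)$ and $r(s)$ be smooth real functions on a compact interval, with $|\epsilon|\le1/2$ and $|\epsilon'|\le1$. Then there is a smooth real symmetric matrix $B(s,\zeta\cdot X)$, vanishing wherever $r$ does, such that $B\zeta\cdot\zeta=0$ and*
$$\operatorname{div}_X\Big(B\nabla_X\big(e^{i\xi\cdot X}+\epsilon e^{i\xi'\cdot X}\big)\Big)=-re^{i\xi'\cdot X},\qquad\|B\|_{C^1}\le Ck^3\|r\|_{C^1}.$$

*Proof.* Put $\theta=\zeta\cdot X$ and $w=1+\epsilon e^{i\theta}$, so that $|w|\ge1/2$. Define $B$ in the basis $(\xi,\zeta)$ by
$$B\zeta\cdot\zeta=0,\qquad B\xi\cdot\zeta=b_1:=\frac{r\cos\theta}{|w|^2},\qquad B\xi\cdot\xi=b_2:=\frac{(r-2\epsilon b_1)(\cos\theta+\epsilon)}{|w|^2}.$$
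Then
$$e^{-i\xi\cdot X}\operatorname{div}_X\big(B\nabla_X(e^{i\xi\cdot X}w)\big)=-b_2w+ib_1w_\theta+i(b_1w)_\theta.$$
We have $\operatorname{Im}(\bar ww_\theta)=\epsilon(\cos\theta+\epsilon)$. The right side, multiplied by $\bar w$, therefore equals
$$-b_2|w|^2-2\epsilon b_1(\cos\theta+\epsilon)+i(b_1|w|^2)_\theta=-r(e^{i\theta}+\epsilon)=-re^{i\theta}\bar w.$$
This proves the identity.

The determinant of $(\xi,\zeta)$ is a nonzero integer, so the dual basis vectors have length at most $2k$. A derivative in $X$ contributes a further factor $|\zeta|\le2k$. The bound follows. ∎

### 4.2 Construction at one scale

**Proposition 4.3.** *Let $G$ be admissible and $0<\gamma\le2$. For every sufficiently small $\ell>0$, there are an admissible $\tilde G$, a number $\mu\ge\ell^{-6}$, and a nonzero $u\in C_c^\infty((-5,5)\times\mathbb T^2)$ such that*
$$|\tilde G-G|+\ell\,|\nabla(\tilde G-G)|\le C\gamma\,\ell\log(1/\ell),\tag{4.2}$$
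$$\|(\mathcal L_{\tilde G}+\mu)u\|\le\exp\big(-\mu^{\frac{1+\gamma}2}\big)\|u\|.\tag{4.3}$$
*The constant $C$ is absolute.*

*Proof.* We write $C$ for absolute constants and $C_G$ for constants that may depend on $G$ but not on $\ell$. All assertions are for $\ell$ small in terms of $G$ and $\gamma$. Set
$$\alpha=16\gamma\,\ell\log(1/\ell),\qquad k_0=\lceil\ell^{-3}\rceil,\qquad\xi_0=(k_0,0),\qquad|\xi|_s=(G_0(s)\xi\cdot\xi)^{1/2}.$$
As $\ell\to0$, we have $\alpha\to0$ and $\alpha/\ell\to\infty$.

*Step 1. The eigenvalue.* Consider $-\partial_s^2+|\xi_0|_s^2$ on $L^2(\mathbb R)$. Its potential is even and at least $k_0^2$. It equals $k_0^2$ on $[-\frac12,\frac12]$ and $2k_0^2$ for $|s|\ge3$. The bottom of the spectrum is therefore an eigenvalue
$$\mu\in[k_0^2,\,k_0^2+\pi^2],$$
with a positive even eigenfunction $F_0$.

*Step 2. The wave vectors.* Removing the layers from $(2,3)$ leaves finitely many open gaps. Fill each gap from the left with as many consecutive intervals of length $\ell$ as possible. List these intervals in increasing order as $I_j=(s_j,s_j+\ell)$, $1\le j\le J$. Then $s_1=2$, $\ \frac1{2\ell}\le J\le\frac1\ell$, and each gap contains at least two of them. Moreover,
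$$s_j-2\le C_G\,j\ell.\tag{4.4}$$
Indeed, $s_j-2=(j-1)\ell$ in the first gap, and afterwards $j\ell$ exceeds the length of that gap.

Put $\zeta_0=(1,0)$. If a layer $E$ lies between $I_j$ and $I_{j+1}$, put $\zeta_j=\zeta_E$. No two of these prescribed indices are adjacent. Choose the remaining $\zeta_j$ successively among $(1,0)$, $(0,1)$, $(1,1)$, so that any two consecutive lines $\mathbb R\zeta_{j-1}$, $\mathbb R\zeta_j$ make an angle of at least $\pi/8$. This is possible because each neighbor excludes at most one of the three candidates.

For $j\ge1$, let $\xi_j$ be the smallest positive integer multiple of $\zeta_j$ with $|\xi_j|_{s_j}\ge(1+\alpha)|\xi_{j-1}|_{s_j}$. Then
$$0\le|\xi_j|_{s_j}-(1+\alpha)|\xi_{j-1}|_{s_j}\le C_G.\tag{4.5}$$
Since $|\partial_s\log|\xi|_s|\le C_G$, inequality (4.4) gives
$$|\xi_j|_{s_j}\ge(1+\alpha)^je^{-C_Gj\ell}\sqrt2\,k_0\ge\sqrt2\,k_0e^{j\alpha/2}.$$
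Write $k_j=|\xi_j|$. For $s\ge1$ we have $\frac{19}{10}I\le G_0\le\frac{21}{10}I$. It follows that
$$k_j\ge\tfrac12k_0e^{j\alpha/2},\qquad|\xi_j|_s^2\ge\tfrac32\mu\quad(s\ge1),\qquad\tfrac12\le k_j/k_{j-1}\le2.\tag{4.6}$$

*Step 3. The decay rates.* For $s\ge1$ and $0\le j\le J$, put $q_j=(|\xi_j|_s^2-\mu)^{1/2}$. By (4.6),
$$q_j\ge|\xi_j|_s/\sqrt3,\qquad k_j/2\le q_j\le2k_j,\qquad|q_j'|\le C_Gk_j.$$
Let $p_j$ solve $p_j'=p_j^2-q_j^2$, with $p_j$ equal to the constant $q_j$ for $s\ge3$. The interval $[k_j/2,2k_j]$ is invariant as $s$ decreases. Hence $p_j$ exists on $[1,\infty)$ and takes its values there. Integrating
$$(p_j-q_j)'=(p_j+q_j)(p_j-q_j)-q_j'$$
backward from $s=3$ gives $|p_j-q_j|\le C_G$. Consequently $|p_j'|\le C_Gk_j$.

By (4.5),
$$0\le q_j(s_j)-q_{j-1}(s_j)\le\sqrt3\,\big(|\xi_j|_{s_j}-|\xi_{j-1}|_{s_j}\big)\le\sqrt{6.3}\,\alpha k_j+C_G.$$
On $I_j$, the function $p_j-p_{j-1}$ differs from this number by at most $C_G(1+k_j\ell)=o(\alpha k_j)$. Thus
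$$|p_j-p_{j-1}|\le3\alpha k_j\qquad\text{on }I_j.$$

Set $N_j=12\alpha k_j\ell$. Since $k_j\ge\ell^{-3}/2$ and $\alpha\ge\ell$, we have $N_j\ge k_j^{1/3}$. The function $F_0$ satisfies $F_0'=-p_0F_0$ on $[1,\infty)$, because the decaying solution is unique up to a factor. For $j\ge1$, define $F_j$ by
$$F_j'=-p_jF_j,\qquad F_j(s_j)=e^{-N_j/2}F_{j-1}(s_j).$$
Then $F_j''=q_j^2F_j$, so $(\mathcal L_{G_0}+\mu)(F_je^{i\xi_j\cdot X})=0$. The bound on $p_j-p_{j-1}$ gives
$$e^{-3N_j/4}\le F_j/F_{j-1}\le e^{-N_j/4}\qquad\text{on }I_j.\tag{4.7}$$

*Step 4. The exchange of modes in $I_j$.* Fix a smooth $\vartheta:\mathbb R\to[0,1]$ with $\vartheta=0$ on $(-\infty,\frac13]$ and $\vartheta=1$ on $[\frac23,\infty)$. On $I_j$, put
$$\Theta=N_j\,\vartheta\Big(\frac{s-s_j}\ell\Big),\qquad\tilde F=e^{-\Theta}F_{j-1},\qquad H_j=\big(2p_{j-1}\Theta'+(\Theta')^2-\Theta''\big)\,\mathbf e\otimes\mathbf e,$$
where $\mathbf e\in\mathbb R^2$ is defined by $\mathbf e\cdot\xi_{j-1}=1$ and $\mathbf e\cdot\xi_j=0$. Both $\tilde Fe^{i\xi_{j-1}\cdot X}$ and $F_je^{i\xi_j\cdot X}$ are annihilated by $\mathcal L_{G_0+H_j}+\mu$ on $I_j\times\mathbb T^2$.

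The angle condition gives $|\mathbf e|\le C/k_j$. Also $|\Theta^{(d)}|\le C\alpha k_j\ell^{1-d}$ for $d=1,2,3$, and $k_j\ell\ge1$. Hence
$$|H_j|\le C\alpha,\qquad|H_j'|\le C\alpha/\ell+C_G\alpha\le2C\alpha/\ell.\tag{4.8}$$

Choose closed intervals $E_j^-$ and $E_j^+$ of length $\ell^2$ inside the open first and last thirds of $I_j$, respectively. Let $\chi_-$ be the affine rescaling of $\vartheta$ from $[0,1]$ to $E_j^-$. Let $\chi_+$ be the rescaling of $1-\vartheta$ to $E_j^+$. Define
$$U=\chi_+\tilde Fe^{i\xi_{j-1}\cdot X}+\chi_-F_je^{i\xi_j\cdot X}\qquad\text{on }I_j.$$
The residual $(\mathcal L_{G_0+H_j}+\mu)U$ vanishes outside $E_j^\pm$. On each of these two intervals,
$$U=F\big(e^{i\xi\cdot X}+\epsilon e^{i\xi'\cdot X}\big),\qquad(\mathcal L_{G_0+H_j}+\mu)U=Fre^{i\xi'\cdot X},$$
with the following data:
$$
\begin{array}{lllll}
E_j^-:&(\xi,\xi')=(\xi_{j-1},\xi_j),&F=\tilde F,&\epsilon=\chi_-F_j/\tilde F,&r=(\chi_-''-2p_j\chi_-')F_j/\tilde F,\\[2pt]
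E_j^+:&(\xi,\xi')=(\xi_j,\xi_{j-1}),&F=F_j,&\epsilon=\chi_+\tilde F/F_j,&r=(\chi_+''-2p_{j-1}\chi_+')\tilde F/F_j.
\end{array}
$$
We have $\tilde F=F_{j-1}$ on $E_j^-$ and $\tilde F=e^{-N_j}F_{j-1}$ on $E_j^+$. By (4.7), the amplitude ratio in each line is at most $e^{-N_j/4}$. Since $\ell^{-2}\le k_j$, this gives
$$\|\epsilon\|_{C^1}+\|r\|_{C^1}\le Ck_j^3e^{-N_j/4}.$$
Lemma 4.2 therefore provides matrices $B_j^\pm$, supported in the interiors of $E_j^\pm$, that cancel the residual. They satisfy
$$\|B_j^\pm\|_{C^1}\le Ck_j^6\exp\big(-k_j^{1/3}/4\big)\le k_j^{-1}\le\alpha.\tag{4.9}$$

*Step 5. Assembly.* Add $\sum_jH_j$ to $G_0$ and $\sum_j(B_j^-+B_j^+)$ to $B$, and extend evenly in $s$. Call the resulting matrix $\tilde G$. The added terms have disjoint supports, so (4.8) and (4.9) give (4.2). The new layers $E_j^\pm$ are disjoint from the old ones and have total length at most $2\ell$. Since the inequalities in Definition 4.1 are strict, $\tilde G$ is admissible.

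Set $U=F_0e^{i\xi_0\cdot X}$ for $0\le s\le2$. Set $U=F_je^{i\xi_j\cdot X}$ between $I_j$ and $I_{j+1}$, and $U=F_Je^{i\xi_J\cdot X}$ after $I_J$. These formulas agree with Step 4 near the ends of each $I_j$, so the even extension of $U$ is smooth. It satisfies $(\mathcal L_{\tilde G}+\mu)U=0$ on the whole cylinder. On the old layers, this follows from (4.1) and the choice of $\zeta_j$.

Each $F_j$ decreases on $[1,\infty)$, and $F_j(s_j)\le F_{j-1}(s_j)$. Hence $F_J(3)\le F_0(2)$, whereas $|U|\ge F_0(2)$ for $1\le s\le2$. For $s\ge3$, we have $F_J(s)=F_J(3)e^{-q(s-3)}$, where by (4.6)
$$q=q_J(3)\ge\tfrac14k_0e^{J\alpha/2}\ge\tfrac14k_0\ell^{-4\gamma}.$$
Let $u$ be the product of $U$ with a fixed cutoff in $s$ that equals one on $[-4,4]$ and is supported in $(-5,5)$. Then
$$\|(\mathcal L_{\tilde G}+\mu)u\|\le Cqe^{-q}\|u\|.$$
Since $\mu^{(1+\gamma)/2}\le Ck_0\ell^{-3\gamma}=o(q)$, this proves (4.3). ∎

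### 4.3 Superposition of the scales

*Proof of Theorem 1.6. Step 1. The limiting matrix.* By (1.4), there is $c_\sigma>0$ such that
$$\sigma(\ell)\ge c_\sigma\,\ell\log(1/\ell)\tag{4.10}$$
for arbitrarily small $\ell$. Start from the admissible matrix $G^0=gI$. For $\nu\ge1$, apply Proposition 4.3 to $G^{\nu-1}$ at a scale $\ell_\nu<1/e$ that satisfies (4.10). This yields $G^\nu$, $\mu_\nu$ and $u_\nu$, which we normalize by $\|u_\nu\|=1$. Write
$$L_\nu=\log(1/\ell_\nu),\qquad\varepsilon_\nu=\exp\big(-\mu_\nu^{(1+\gamma)/2}\big).$$
At each stage, take the next scale so small that
$$L_{\nu+1}\ge2L_\nu,\qquad\ell_{\nu+1}L_{\nu+1}\le\tfrac12\ell_\nu L_\nu,\qquad\ell_{\nu+1}L_{\nu+1}\|\nabla u_\nu\|\le\varepsilon_\nu.$$
By (4.2), $G^\nu$ converges uniformly to a matrix $G$ with $I\le G\le3I$ and $|G-G^\nu|\le C\ell_{\nu+1}L_{\nu+1}$. Moreover $\mu_\nu\to\infty$, and (4.3) gives
$$\|(\mathcal L_G+\mu_\nu)u_\nu\|_{H^{-1}}\le C\varepsilon_\nu.\tag{4.11}$$

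Let $z,z'$ be points of the cylinder at distance $r\in(\ell_{\nu+1},\ell_\nu]$. Use the gradient bound in (4.2) for the first $\nu$ increments and the uniform bound for the others. This gives
$$|G(z)-G(z')|\le Cr+C\gamma\big(rL_\nu+\ell_{\nu+1}L_{\nu+1}\big).$$
Each term in parentheses is at most $r\log(1/r)$. By (4.10), each is also at most $\sigma(r)/c_\sigma$, because $\sigma(r)/r$ is nonincreasing and $\sigma$ is nondecreasing. Thus $G\in C^\sigma$, and $G$ is log-Lipschitz with leading coefficient at most $C\gamma$.

*Step 2. Transfer to $\Omega$.* Appendix A gives a smooth embedding
$$\Phi:[-6,6]\times\mathbb T^{n-1}\to\Omega\setminus\overline\omega$$
with constant Jacobian. Let $\hat G=\operatorname{diag}(1,G,I_{n-3})$, and regard $G$ and $u_\nu$ as independent of the last $n-3$ variables. Take a smooth cutoff $0\le\eta\le1$ on $\Omega$, supported in $\Phi(\{|s|<6\})$ and equal to one on $\Phi(\{|s|\le5\})$. Define
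$$A=\eta\,\big(D\Phi\,\hat G\,D\Phi^{\mathsf T}\big)\circ\Phi^{-1}+(1-\eta)I.$$
Then $A\in C^\sigma$, and Assumption 1.1 holds with $D_1=C^*\gamma$. The constants $\Lambda$ and $C^*$ depend only on $\Phi$ and $\eta$.

Since the Jacobian is constant, the change of variables multiplies the energy form and the $L^2$ product by the same number. Hence (4.11) carries over to $u_\nu\circ\Phi^{-1}$, extended by zero. Take its real or imaginary part, whichever has the larger norm, and normalize. We obtain real functions $\phi_\nu\in C_c^\infty(\Omega\setminus\overline\omega)$ with
$$\|\phi_\nu\|=1,\qquad R_\nu:=\operatorname{div}(A\nabla\phi_\nu)+\mu_\nu\phi_\nu,\qquad\|R_\nu\|_{H^{-1}(\Omega)}\le C\varepsilon_\nu.$$

*Step 3. The lower bound on the cost.* Suppose that $h$ drives $y_0=\phi_\nu$ to zero in time $T$. Since $\phi_\nu$ vanishes on $\omega$,
$$\frac d{dt}\Big(e^{\mu_\nu t}(y(t),\phi_\nu)\Big)=e^{\mu_\nu t}\langle R_\nu,y(t)\rangle.$$
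The energy identity and Poincaré's inequality give $\|y\|_{L^2(0,T;H_0^1)}\le C(1+\|h\|)$, with $C$ independent of $T$ and $\nu$. Integrating over $(0,T)$, we find $1\le C\sqrt T\,e^{\mu_\nu T}\varepsilon_\nu(1+\|h\|)$. Therefore
$$1+\mathcal C(T)\ge\frac1{C\sqrt T}\exp\Big(\mu_\nu^{\frac{1+\gamma}2}-\mu_\nu T\Big)\qquad(T>0,\ \nu\ge1).$$

If $\gamma>1$, letting $\nu\to\infty$ shows that $\mathcal C(T)=\infty$ for every $T$. This proves (i).

If $\gamma<1$, take $T_\nu=\frac12\mu_\nu^{(\gamma-1)/2}$, which tends to zero. The exponent then equals $\frac12(2T_\nu)^{-(1+\gamma)/(1-\gamma)}$. Discarding finitely many indices proves (ii). ∎

## Appendix A. Construction of the volume-preserving coordinates

We show that every ball in $\mathbb R^n$ contains the image of a smooth embedding of $[-6,6]\times\mathbb T^{n-1}$ with constant Jacobian.

For $d=1$, the identity embeds $[-1,1]$ in $\mathbb R$. Suppose that $\Psi$ embeds $[-1,1]\times\mathbb T^{d-1}$ in $\mathbb R^d$. After a translation, $\Psi_d>0$. Then
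$$(\Psi_1,\dots,\Psi_{d-1},\Psi_d\cos\theta,\Psi_d\sin\theta)$$
embeds $[-1,1]\times\mathbb T^d$ in $\mathbb R^{d+1}$. Induction, followed by a dilation and a translation, gives an embedding $\Psi(r,X)$ of $[-1,1]\times\mathbb T^{n-1}$ in the prescribed ball.

Replace $r$ by the coordinate
$$s=c\int_0^r|\det D\Psi(r',X)|\,dr'.$$
For large $c$, the range of $s$ contains $[-6,6]$ for every $X$. The map $\Phi(s,X)=\Psi(r(s,X),X)$ is then an embedding with $|\det D\Phi|=1/c$.
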